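\documentclass[11pt]{amsart}

\usepackage{geometry}
\usepackage{amsfonts,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Tr}{\operatorname{Tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}
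\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Rational points on very general hypersurfaces]{On the finiteness of rational points on very general hypersurfaces of low degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a very general complete intersection surface of general type, for instance a very general quintic in $\bP^3$, has finitely many points in every finitely generated field. We also prove the strong form of Lang's conjecture for very general hypersurfaces of degree $d\ge(3N+1)/2$ in $\bP^N$, with the union of the lines as exceptional set. The same argument shows that a very general sextic threefold is algebraically hyperbolic.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A complex projective variety is called \emph{Mordellic} if it has finitely many points in every finitely generated field of definition. Lang conjectured that a variety of general type has this property outside a proper closed subset \cite{Lan86}; see \cite{Jav20} for a survey. This is known for subvarieties of abelian varieties \cite{Fal94} and for varieties whose cotangent bundle is ample and globally generated \cite{Mor95}. Over function fields there are further results for varieties with ample cotangent bundle \cite{Nog81}, for finite covers of abelian varieties \cite{XY23}, and for general families of hypersurfaces of sufficiently large degree \cite{Mou12}.

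Much more is known about the curves on a very general hypersurface of degree $d$ in $\bP^N$, thanks to \cite{Cle86,Ein88,Xu94,Voi96,Pac04,CR04}. Such a hypersurface is algebraically hyperbolic when $N=3$ and $d\ge5$ \cite{CR19}, when $N=4$ and $d\ge7$, and when $N\ge5$ and $d\ge2N-2$ (see \cite{Yeo22}, where the sextic threefold is left open). It is algebraically hyperbolic outside its lines when $d\ge(3N+2)/2$ \cite{CR22}.

In this article we prove the finiteness of rational points in all of these degrees. For a projective variety $X\subseteq\bP^N$, let $\Lambda(X)$ be the closed subset swept out by the lines that $X$ contains over an algebraic closure. We call a complete intersection over an extension of a field $k$ \emph{generic over $k$} if it has equations whose coefficients are algebraically independent over $k$. A complex complete intersection is \emph{very general} if it is generic over $\overline{\bQ}$.

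\begin{thm}\label{thm: hypersurfaces}
Let $L$ be a finitely generated extension of an algebraically closed field $k$ of characteristic $0$. Let $X\subset\bP^N_L$, $N\ge3$, be a hypersurface of degree $d$ which is generic over $k$.

If $2d\ge3N+1$, then all but finitely many points of $X(L)$ lie in $\Lambda(X)$.
\end{thm}

Here $X$ is of general type, so $\Lambda(X)\neq X$. Thus the strong form of Lang's conjecture holds for $X$, with the smallest possible exceptional set. In particular we can decide, with one exception, which very general hypersurfaces are Mordellic.

\begin{cor}\label{cor: Mordellic}
Let $X\subset\bP^N_\bC$, $N\ge3$, be a very general hypersurface of degree $d$, and assume that $(N,d)\ne(4,6)$. Then $X$ is Mordellic if and only if $d\ge\max\{5,2N-2\}$.
\end{cor}

The argument also applies in higher codimension, where it again gives the optimal result for surfaces.

\begin{thm}\label{thm: complete intersections}
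Let $k$ and $L$ be as in Theorem \ref{thm: hypersurfaces}. Let $X\subset\bP^N_L$ be a complete intersection of dimension $n\ge2$ which is generic over $k$, and write $\omega_X=\cO_X(e)$. Assume that $2e>n$, or that $n=2$ and $e=1$. Then all but finitely many points of $X(L)$ lie in $\Lambda(X)$.

In particular, every very general complete intersection surface of general type is Mordellic.
\end{thm}

Both theorems come from a height inequality, Theorem \ref{thm: height inequality}. When we apply it to the generic point of a curve we gain one derivation, and hence a slightly larger range of degrees.

\begin{thm}\label{thm: curves}
Let $X\subset\bP^N_\bC$, $N\ge3$, be a very general hypersurface of degree $d$ with $2d\ge3N$. Then there is an $\epsilon>0$ such that
\[
2g(C)-2\ge\epsilon\deg f^*\cO_X(1)
\]
for every smooth projective curve $C$ and every non-constant morphism $f:C\to X$ whose image is not contained in $\Lambda(X)$.

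In particular, a very general sextic threefold is algebraically hyperbolic.
\end{thm}

Our method does not give the finiteness of rational points when $N+2\le d<(3N+1)/2$. This range includes the sextic threefold. The method also says nothing about hypersurfaces defined over number fields.

\medskip

Several ideas in the proof come from earlier work. Bounding heights by differentiating a rational point goes back to Manin and Grauert \cite{Man63,Gra65}. Presenting a normal bundle as a quotient of the bundle of forms that vanish at a point is the method of Clemens, Ein and Voisin \cite{Cle86,Ein88,Voi96}. Lemma \ref{lem: contact} is a version of the integrability argument of Voisin, Pacienza and Clemens--Ran \cite{Voi96,Pac04,CR04}. Coskun and Riedl treated a borderline case by means of a scroll of small degree \cite{CR19}, and Proposition \ref{prop: linear} plays the same role here.

The difficulty with rational points is that their normal space can have dimension $\dim X$, which is one more than for curves. Already for the quintic surface, linear forms then only place the point in a plane of small height. We get past this by comparing Harder--Narasimhan filtrations in degree two, which places the point on a conic of small height (Proposition \ref{prop: conic}).

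\section{Preliminaries}

All fields have characteristic $0$. A \emph{complete intersection} $X\subset\bP^N$ is cut out by forms $F_1,\dots,F_c$ of degrees $d_1,\dots,d_c\ge2$. Linear equations can be removed by eliminating variables, and this preserves genericity. We always assume that $n:=N-c\ge2$, and we put
\[
e:=d_1+\dots+d_c-N-1.
\]
A generic complete intersection is smooth. We write $\alpha\ll\beta$ if $\alpha\le\gamma\beta$ for a constant $\gamma>0$ that depends only on $N,d_1,\dots,d_c$. Note that $\alpha\ll0$ means $\alpha\le0$.

\medskip

Let $C$ be a smooth projective geometrically connected curve over a field $\kappa$, and let $E=\kappa(C)$. Let $S=\bigoplus_jS_j=E[z_0,\dots,z_N]$. We regard $S_j$ as the generic fiber of the trivial vector bundle on $C$ whose basis is the set of monomials. A subspace of the generic fiber of a vector bundle is the generic fiber of a unique subbundle, and we use the same letter for both. In this way every subquotient of a finite sum of spaces $S_j$ is a vector bundle on $C$. Multiplication by a monomial is a morphism of vector bundles.

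\begin{defn}
The \emph{height} of a subspace $A\subseteq S_j$ is $h(A):=-\deg A\ge0$. The \emph{height} of a point $x\in\bP^N(E)$ is $h(x):=\deg x^*\cO(1)$, where $x$ is viewed as a morphism $C\to\bP^N$.
\end{defn}

If $\fm\subset S$ is the ideal of $x$, then $S_j/\fm_j=x^*\cO(j)$, so $h(\fm_j)=jh(x)$.

\begin{defn}
The \emph{slopes} of a vector bundle $M$ of rank $r$ on $C$ are the $r$ slopes of its Harder--Narasimhan filtration, counted with multiplicity. For $t\in\bR$, let $M^t$ be the largest step of this filtration all of whose slopes are at least $t$, and put
\[
\rho_M(t):=\rk(M/M^t).
\]
\end{defn}

Thus $\rho_M(t)$ is the number of slopes smaller than $t$. It is a non-decreasing and left continuous function of $t$.

\begin{lem}\label{lem: HN}
Let $M$ and $M'$ be vector bundles on $C$.
\begin{enumerate}
\item Every morphism $M\to M'$ maps $M^t$ into $(M')^t$. In particular, if the images of such morphisms span the generic fiber of $M'$ and all slopes of $M$ are at least $t$, then all slopes of $M'$ are at least $t$.
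\item The slopes of a subspace $A\subseteq S_j$ lie in $[-h(A),0]$.
\item We have $-\deg M\le\int_{-\infty}^0\rho_M(t)\,dt$, with equality if $M$ has no positive slope.
\end{enumerate}
\end{lem}

\begin{proof}
There is no nonzero morphism from a semistable bundle to a semistable bundle of smaller slope, and (1) follows. A subsheaf of a trivial bundle has degree at most $0$, and the slopes of $A$ add up to $-h(A)$. This gives (2). The integral in (3) is the sum of the absolute values of the negative slopes.
\end{proof}

We will use the following form of B\'ezout's inequality.

\begin{lem}\label{lem: Bezout}
Let $A_i\subseteq S_{j_i}$, $1\le i\le s$, be subspaces with $j_i\le d$. If $x\in\bP^N(E)$ is an isolated point of their common zero locus, then
\[
h(x)\le Nd^{N-1}\sum_ih(A_i).
\]
\end{lem}

\begin{proof}
We may assume that all $A_i$ are nonzero. The bundle $A_i^\vee$ is globally generated, and hence so is $A_i\otimes\det A_i^\vee\simeq\bigwedge^{\rk A_i-1}A_i^\vee$. Therefore $A_i$ is spanned by forms which come from sections of $\det A_i^\vee\boxtimes\cO(j_i)$ on $Y_0:=C\times\bP^N$. The graph of $x$ is an irreducible component of the common zero locus of all these sections.

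We can thus find subvarieties $Y_0\supset Y_1\supset\dots\supset Y_N$ such that $Y_N$ is the graph and $Y_{l+1}$ is a component of the divisor cut on $Y_l$ by one of the sections. Let $H$ be the class of $\cO(1)$, and let $D$ be the class of $(\bigotimes_i\det A_i^\vee)\boxtimes\cO(d)$. The classes $H$ and $D$ are nef, and so is the difference between $D$ and the class of any of our sections. Hence $H\cdot D^{N-l}\cdot Y_l$ does not increase with $l$. It follows that $h(x)=H\cdot Y_N\le H\cdot D^N$, which is the stated bound.
\end{proof}

The next lemma collects the classical facts about plane curves that we need.

\begin{lem}\label{lem: plane curves}
Let $X$ be a complete intersection over an algebraically closed field, and assume that $X$ is generic over $\bQ$.
\begin{enumerate}
\item If $e\ge n-2$, then $X$ contains no line.
\item If $X$ is a hypersurface of degree $d$ with $2d\ge3N$, then $X$ contains no smooth conic.
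\item If $n=2$, $c\ge2$ and $e\ge1$, then $X$ contains no plane curve.
\end{enumerate}
\end{lem}

\begin{proof}
In each case the equations for which the conclusion fails form a constructible set defined over $\bQ$, and it suffices to see that this set is not dense.

Lines depend on $2N-2$ parameters, and each line imposes $\sum(d_i+1)=2N+1+e-n$ conditions. Smooth conics depend on $3N-1$ parameters, and each imposes $2d+1$ conditions on a hypersurface. This proves (1) and (2).

Meeting some plane in positive dimension is a closed condition, so one example suffices for (3). The Noether--Lefschetz theorem \cite{Del73} provides a smooth complex complete intersection surface $X$ of the given degrees whose Picard group is generated by $\cO_X(1)$. Every hyperplane section of $X$ is then irreducible and reduced. As $N\ge4$, a plane curve on $X$ would lie in two distinct hyperplane sections, which is impossible.
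\end{proof}

\section{Derivations and lines}

In this section we attach to a rational point a vector bundle $Q$ and bound its degree from above. We then bound the height of the point when a large quotient of $Q$ is supported on a line. The following notation is in force until the end of Section \ref{section: height}.

\begin{setting}\label{setting}
Let $C$, $E$ and $S$ be as above, and put $V:=\bigoplus_{i=1}^cS_{d_i}$. Let $F=(F_1,\dots,F_c)\in V$ define a smooth complete intersection $X\subset\bP^N_E$ with $e\ge1$. Let $R$ be an effective divisor on $C$, possibly zero. Let $\partial_1,\dots,\partial_s$ be derivations of $E$, which need not vanish on $\kappa$. They act on $S$ through the coefficients. We assume that
\begin{enumerate}
\item the $E$-vector space $\cD$ spanned by the $\partial_j$ is closed under commutators,
\item $\partial_j(\cO_C)\subseteq\cO_C(R)$ for all $j$, and
\item the coefficients of $F$ and of all the $\partial_jF$ lie in $H^0(C,\cO_C(R))$.
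\end{enumerate}
We fix a point $x\in X(E)$ with ideal $\fm\subset S$, and we put
\[
h:=h(x),\qquad b:=\deg R,\qquad \nu:=\dim V+N.
\]
For a homogeneous ideal $I\subseteq S$ we write $I_V:=\bigoplus_iI_{d_i}\subseteq V$.
\end{setting}

Let $\cA$ be the space of derivations $\theta$ of the ring $S$ which preserve degrees and satisfy $\theta|_E\in\cD$. It is spanned over $E$ by the $\partial_j$ and the $z_i\,\partial/\partial z_l$. Let
\[
\cA_x:=\{\theta\in\cA\mid\theta(\fm)\subseteq\fm\}.
\]
Both $\cA$ and $\cA_x$ are $E$-vector spaces closed under commutators.

\begin{defn}
We put
\[
T:=\{\theta F\mid\theta\in\cA_x\}\subseteq\fm_V,\qquad Q:=\fm_V/T,\qquad q:=\rk Q.
\]
For a line $\ell\subset\bP^N_E$ through $x$ with ideal $\fl$, we put $q(\ell):=\dim\fm_V/(T+\fl_V)$.
\end{defn}

\begin{lem}\label{lem: degree of Q}
In Setting \ref{setting} the following hold.
\begin{enumerate}
\item $\deg Q\le-eh+\nu b$.
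\item If the $\partial_jF$ span $V$, then $q\le n$. If moreover some $\partial\in\cD$ kills $F$ but does not kill all the affine coordinates of $x$, then $q\le n-1$.
\end{enumerate}
\end{lem}

\begin{proof}
Each $\theta\in\cA$ induces an $E$-linear map $\bar\theta:\fm_1\to S_1/\fm_1$, which vanishes exactly when $\theta\in\cA_x$. The bundle $M:=\Hom(\fm_1,S_1/\fm_1)$ has rank $N$ and degree $(N+1)h$. Let
\[
\widetilde T:=\{(\theta F,\bar\theta)\mid\theta\in\cA\}\subseteq V\oplus M.
\]
The projection $\widetilde T\to M$ has kernel $T$. It is generically surjective, since $\cA$ contains all $E$-linear derivations that preserve degrees. Hence
\[
\rk\widetilde T=\rk T+N,\qquad\deg\widetilde T\le\deg T+(N+1)h.
\]
By conditions (2) and (3) of Setting \ref{setting}, the generators $\partial_j$ and $z_i\,\partial/\partial z_l$ of $\cA$ give global sections of $\widetilde T(R)$. So $\deg\widetilde T\ge-\nu b$. Since $\deg\fm_V=-(e+N+1)h$, we obtain (1).

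For (2), note that $q=\dim V-c-\rk T=n+\dim V-\rk\widetilde T$. The first assumption says that $\widetilde T\to V$ is generically surjective. The second provides a nonzero element $(0,\bar\partial)$ of its kernel.
\end{proof}

The next lemma is the only place where commutators are used.

\begin{lem}\label{lem: contact}
Assume that $q\le2e$. Let $\ell\subset\bP^N_E$ be a line through $x$ with $q(\ell)>e$, and let $y$ be a nonzero linear form on $\ell$ which vanishes at $x$. Then $F_i|_\ell\in E\,y^{d_i}$ for every $i$.
\end{lem}

\begin{proof}
Write $q':=q(\ell)$. Choose a basis $u_1,\dots,u_{N-1},y,z$ of $S_1$ such that the $u_j$ span $\fl_1$ and $y\in\fm_1$ lifts the given form. Then $S/\fl=E[y,z]$.

Define an $E$-linear map $\psi:\cA_x\to\fl_1^\vee$ by
\[
\theta u\equiv\psi(\theta)(u)\,y\pmod{\fl_1}\qquad(u\in\fl_1).
\]
Its kernel consists of the $\theta\in\cA_x$ which preserve $\fl$. For $w\in\fl_1^\vee$, let $D_w\in\cA_x$ be the $E$-linear derivation with $D_wu_j=w(u_j)y$ and $D_wy=D_wz=0$. Then $\psi(D_w)=w$. So $\psi$ is surjective, and $\theta-D_{\psi(\theta)}$ preserves $\fl$ for every $\theta\in\cA_x$.

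\begin{claim}\label{claim: psi vanishes}
The map $\psi$ vanishes on $\cB:=\{\theta\in\cA_x\mid\theta F\in\fl_V\}$.
\end{claim}

\begin{proof}
Let $W:=\psi(\cB)$, $p:=\dim W$ and $\cB_0:=\cB\cap\ker\psi$. Consider the $E$-linear map
\[
\Phi:\fl_V\to\Hom\bigl(W,\fm_V/(T+\fl_V)\bigr),\qquad\Phi(G)(w):=D_wG.
\]
If $G=\sum_ju_jP_j$, where the $P_j$ are tuples of forms in $y$ and $z$, then $D_wG=y\sum_jw(u_j)P_j$. The $P_j$ are arbitrary, so $\Phi$ is surjective and has rank $pq'$.

Let $\theta\in\cB$ and $\theta_0\in\cB_0$. We have
\[
\theta(\theta_0F)-\theta_0(\theta F)=[\theta,\theta_0]F\in T.
\]
Both $\theta F$ and $\theta_0F$ lie in $\fl_V$, and both $\theta_0$ and $\theta-D_{\psi(\theta)}$ preserve $\fl$. Hence $D_{\psi(\theta)}(\theta_0F)\in T+\fl_V$. This shows that $\Phi$ vanishes on $\cB_0F$.

The space $\cB F=T\cap\fl_V$ has codimension $q-q'$ in $\fl_V$, and $\cB_0F$ has codimension at most $p$ in $\cB F$. Therefore $pq'\le p+q-q'$. Since $q'\ge e+1$ and $q\le2e$, we get
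\[
pe\le p(q'-1)\le q-q'\le e-1,
\]
and so $p=0$.
\end{proof}

Let $f:=F|_\ell$. The map $\theta\mapsto(\theta F)|_\ell$ identifies $\cA_x/\cB$ with $(T+\fl_V)/\fl_V$, whose dimension is $\sum d_i-q'\le N$. By Claim \ref{claim: psi vanishes}, $\ker\psi$ contains $\cB$, and it has codimension $N-1$ in $\cA_x$. So $(\ker\psi)/\cB$ has dimension at most $1$. The $E$-linear derivations $y\,\partial/\partial z$ and $z\,\partial/\partial z$ belong to $\ker\psi$. Thus $y\,\partial f/\partial z$ and $z\,\partial f/\partial z$ are linearly dependent over $E$. This forces $\partial f/\partial z=0$, which is the assertion.
\end{proof}

\begin{prop}\label{prop: special line}
Assume that $q\le2e$, and that there is a line $\ell\subset\bP^N_E$ through $x$ with $q(\ell)>e$ and $\ell\not\subseteq X$. Then $h\ll b$.
\end{prop}

\begin{proof}
Let $q':=q(\ell)$ and $\delta:=\deg(\fm_1/\fl_1)$, so that $h(\fl_1)=h+\delta$. By Lemma \ref{lem: contact}, some $F_i$ restricts to a nonzero global section of $(\fm_1/\fl_1)^{\otimes d_i}(R)$. Hence $\delta\ge-b$.

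Consider the exact sequence of vector bundles
\[
0\to(T+\fl_V)/T\to Q\to\fm_V/(T+\fl_V)\to0.
\]
Multiplication by monomials shows that the third term is generically spanned by images of $\fm_1/\fl_1$, and the first term by images of $\fl_1$. By Lemma \ref{lem: HN}, their slopes are at least $\delta$ and at least $-(h+\delta)$ respectively. As $0<2q'-q\le q$ and $q-q'\le e-1$, we find
\[
\deg Q\ge q'\delta-(q-q')(h+\delta)=(2q'-q)\delta-(q-q')h\ge-qb-(e-1)h.
\]
Together with Lemma \ref{lem: degree of Q}(1) this gives $h\le(\nu+q)b$.
\end{proof}

\section{The height inequality}\label{section: height}

We keep Setting \ref{setting}. By Proposition \ref{prop: special line}, it remains to bound $h$ under the condition
\begin{equation}\label{eq: no special line}
q\le2e,\quad\text{and}\quad q(\ell)\le e\ \text{ for every line }\ell\subset\bP^N_E\text{ through }x.
\end{equation}
We do so by finding equations of small height which vanish at $x$, beginning with linear ones.

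\begin{prop}\label{prop: linear}
Assume \eqref{eq: no special line}, and let $P:=(\fm_1)^{-\nu b}$. Then $h(P)\ll b$, and $P$ has codimension at most $2$ in $\fm_1$. If $q<2e$, then it has codimension at most $1$.
\end{prop}

\begin{proof}
The slopes of $P$ are at least $-\nu b$, so $h(P)\le N\nu b$.

Write $r(t):=\rho_{\fm_1}(t)$, and let $I$ be the ideal generated by $(\fm_1)^t$. By Lemma \ref{lem: HN}(1), the image of $I_V$ in $Q$ lies in $Q^t$. So $\rho_Q(t)=0$ if $r(t)=0$. If $r(t)=1$, then $I$ is the ideal of a line $\ell$ through $x$, and $\rho_Q(t)\le q(\ell)\le e$. In all cases $\rho_Q(t)\le q\le2e$.

Consequently the function $e\,r(t)-\rho_Q(t)$ is non-negative. It is at least $1$ wherever $r(t)\ge3$, and also wherever $r(t)=2$ if $q<2e$. By Lemmas \ref{lem: HN} and \ref{lem: degree of Q},
\[
\int_{-\infty}^0\bigl(e\,r(t)-\rho_Q(t)\bigr)\,dt\le eh+\deg Q\le\nu b.
\]
Since $r$ is non-decreasing, it follows that $r(t)\le2$ for all $t<-\nu b$, and that $r(t)\le1$ for these $t$ if $q<2e$. By left continuity the same bounds hold for $t=-\nu b$.
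\end{proof}

A plane meets a hypersurface in positive dimension, so for hypersurfaces with $q=2e$ we need one more equation.

\begin{prop}\label{prop: conic}
Assume \eqref{eq: no special line}. Suppose that $X$ is a hypersurface and that the zero locus of $P=(\fm_1)^{-\nu b}$ is a plane $\Pi$. Then there is a subspace $A\subseteq\fm_2$ with $h(A)\ll b$ which does not vanish identically on $\Pi$.
\end{prop}

\begin{proof}
Let $d=N+1+e\ge5$ be the degree of $X$. We proceed in three steps.

\medskip

\textbf{Step 1.} We first pass to three variables. Put $\bar Q:=\fm_d/(T+PS_{d-1})$. The kernel of $Q\to\bar Q$ is generically spanned by images of $P$, so its slopes are at least $-\nu b$. By Lemma \ref{lem: degree of Q},
\begin{equation}\label{eq: degree of Qbar}
-\deg\bar Q\ge eh-(q+1)\nu b.
\end{equation}
After renumbering the variables, we may assume that $z_0,z_1,z_2$ form a basis of $S_1/P$. The subring $S':=E[z_0,z_1,z_2]$ then maps isomorphically onto the coordinate ring of $\Pi$. Its ideal $\fm':=\fm\cap S'$ is the ideal of the point $x'=(x_0:x_1:x_2)\in\bP^2(E)$, and $h(x')\le h$. The morphism of vector bundles $\fm'_d\to\bar Q$ is generically surjective.

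For $u\in\fm_1$ the derivation $u\,\partial/\partial z_i$ lies in $\cA_x$, so $u\,\partial F/\partial z_i\in T$. Let $J\subseteq S'_{d-1}$ be spanned by the restrictions to $\Pi$ of the $N+1$ partial derivatives of $F$. Then $\fm'_1J$ maps to zero in $\bar Q$. Since $X$ is smooth, the elements of $J$ have no common zero.

\medskip

\textbf{Step 2.} The bundle $\fm'_2$ has rank $5$. Write $r(t):=\rho_{\fm'_2}(t)$. We show that
\begin{equation}\label{eq: rank comparison}
\rho_{\bar Q}(t)\le\frac e2\min\{r(t),4\}\qquad\text{for all }t.
\end{equation}
This is clear if $r(t)\ge4$, because $\rk\bar Q\le2e$. Assume that $r(t)\le3$, so that $U:=(\fm'_2)^t$ has dimension at least $2$. By Lemma \ref{lem: HN}(1), $US'_{d-2}$ maps into $\bar Q^t$.

Suppose first that the elements of $U$ have a common linear factor $u$, and write $U=uU_1$ with $U_1\subseteq S'_1$. Then $\dim U\le3$, so $r(t)\ge2$. Multiplication by a nonzero linear form is injective on every fiber, so $U\simeq Eu\otimes U_1$ as vector bundles. The slopes of $U$ are at least $t$, and neither factor has a positive slope. Hence the slopes of both $Eu$ and $U_1$ are at least $t$. As $\fm'$ is prime, one of these two spaces is contained in $\fm'_1$. So $(\fm'_1)^t$ contains a nonzero form $v$, and $vS'_{d-1}$ maps into $\bar Q^t$. For the line $\ell=\Pi\cap\{v=0\}$ we obtain
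\[
\rho_{\bar Q}(t)\le q(\ell)\le e\le\frac e2\,r(t).
\]

Suppose next that the elements of $U$ have no common factor. Then $U$ contains two coprime conics. They generate the ideal of a subscheme $\Gamma\subset\bP^2_E$ of length $4$ which contains $x'$. Let $B:=H^0(\Gamma,\cO_\Gamma)$, and trivialize $\cO_\Gamma(1)$ by a linear form with no zero on $\Gamma$. The restriction map $S'_j\to B$ is injective for $j=1$ and surjective for $j\ge2$. The image of $\fm'_j$ for $j\ge2$ is the ideal $\fn\subset B$ of $x'$, which has dimension $3$. Since $d-2\ge2$, the image of $US'_{d-2}$ is the ideal $\fa\subseteq\fn$ generated by the image of $U$, and $\dim\fn/\fa\le r(t)$.

Choose $G\in J$ with no zero on $\Gamma$. The generic fiber of $\bar Q/\bar Q^t$ is a quotient of
\[
\fn/(\fa+G\fm'_1).
\]
As $G$ is a unit of $B$, the subspace $G\fm'_1\subseteq\fn$ has dimension $2$ and generates the ideal $\fn$. The first property gives $\rho_{\bar Q}(t)\le1$. The second shows that $G\fm'_1\not\subseteq\fa$ unless $\fa=\fn$, so that $\rho_{\bar Q}(t)=0$ when $r(t)\le1$. Thus $\rho_{\bar Q}(t)\le r(t)/2$, and \eqref{eq: rank comparison} is proved.

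\medskip

\textbf{Step 3.} Let $-\mu\le0$ be the largest slope of $\fm'_2$. Then $r(t)=5$ exactly when $t>-\mu$. By Lemma \ref{lem: HN}(3),
\[
\int_{-\infty}^0\min\{r(t),4\}\,dt=2h(x')-\mu\le2h-\mu.
\]
Combining this with \eqref{eq: degree of Qbar} and \eqref{eq: rank comparison}, we get
\[
eh-(q+1)\nu b\le\int_{-\infty}^0\rho_{\bar Q}(t)\,dt\le eh-\frac e2\mu.
\]
Hence $\mu\ll b$. The space $A:=(\fm'_2)^{-\mu}$ has height at most $5\mu$. It is a nonzero subspace of $S'_2$, so it does not vanish identically on $\Pi$.
\end{proof}

\begin{thm}\label{thm: height inequality}
In Setting \ref{setting}, assume that $x\notin\Lambda(X)$ and that one of the following holds:
\begin{enumerate}
\item $q<2e$;
\item $q\le2e$, and $X_{\bar E}$ contains no plane curve;
\item $q\le2e$, $X$ is a hypersurface, and $X_{\bar E}$ contains no smooth conic.
\end{enumerate}
Then $h(x)\ll\deg R$.
\end{thm}

\begin{proof}
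By Proposition \ref{prop: special line} we may assume \eqref{eq: no special line}. Let $P$ be as in Proposition \ref{prop: linear}, and let $\Pi\ni x$ be its zero locus. We have $h(P)\ll b$ and $h(EF_i)\le b$ for all $i$.

If $\dim\Pi\le1$, then $X\cap\Pi$ is finite because $x\notin\Lambda(X)$. This is always the case under (1). Under (2) the intersection $X\cap\Pi$ is also finite when $\Pi$ is a plane. In both situations Lemma \ref{lem: Bezout} gives $h\ll b$.

Assume finally that (3) holds and that $\Pi$ is a plane. Let $A$ be given by Proposition \ref{prop: conic}. The common zero locus of $P$ and $A$ lies in a conic of $\Pi$. Each geometric component of this conic through $x$ is a line or a smooth conic, so it is not contained in $X_{\bar E}$. Hence $x$ is an isolated common zero of $P$, $A$ and $F$, and Lemma \ref{lem: Bezout} applies again.
\end{proof}

\begin{rem}
The bound in Theorem \ref{thm: height inequality} has no constant term and does not involve the genus of $C$. In particular it gives $h(x)=0$ when $R=0$. This is what allows us to pass from bounded height to finiteness.
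\end{rem}

\section{Rational points and curves}

We now deduce the results of the introduction from Theorem \ref{thm: height inequality}.

\begin{proof}[Proof of Theorems \ref{thm: hypersurfaces} and \ref{thm: complete intersections}]
For a hypersurface, the inequality $2d\ge3N+1$ is equivalent to $2e\ge n$. So in all cases $2e\ge n$, and if equality holds, then $X$ is a hypersurface or a surface.

Complete the coefficients of the equations $F$ of $X$ to a transcendence basis $t_1,\dots,t_s$ of $L/k$. The derivations $\partial_j:=\partial/\partial t_j$ of $L$ commute, and the $\partial_jF$ span the space of all tuples of forms of degrees $d_1,\dots,d_c$. Whenever we use these derivations in Setting \ref{setting}, we have $q\le n$ by Lemma \ref{lem: degree of Q}(2). By Lemma \ref{lem: plane curves}, one of the three conditions of Theorem \ref{thm: height inequality} then holds.

Let $Z:=X(L)\setminus\Lambda(X)$.

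\medskip

\textbf{Step 1.} We bound the heights of the points of $Z$. For $1\le i\le s$, let $\kappa_i$ be the algebraic closure in $L$ of $k_i:=k(t_j\mid j\ne i)$. Then $L$ is the function field of a smooth projective geometrically connected curve $C_i$ over $\kappa_i$. Denote the associated height by $h_i$.

Each $\partial_j$ preserves $\kappa_i$, and $C_i$ is covered by finitely many spectra of finitely generated $\kappa_i$-algebras. So there is an effective divisor $R_i$ on $C_i$ with $\partial_j(\cO_{C_i})\subseteq\cO_{C_i}(R_i)$ for all $j$. After enlarging $R_i$, all the conditions of Setting \ref{setting} hold. The divisor $R_i$ does not depend on the point, so Theorem \ref{thm: height inequality} shows that $h_i$ is bounded on $Z$.

\medskip

\textbf{Step 2.} We show that there is a finite-dimensional $k$-subspace $W\subset L$ such that every point of $Z$ has homogeneous coordinates in $W$.

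Let $K:=k(t_1,\dots,t_s)$. Choose a basis $(\beta_l)$ of $L/K$, and let $(\beta_l^*)$ be the dual basis for the trace form. An affine coordinate $a$ of a point of $Z$ can be written as
\[
a=\sum_l\Tr_{L/K}(a\beta_l^*)\,\beta_l.
\]
By Step 1, the polar divisor of $a\beta_l^*$ on $C_i$ has bounded degree. The degree in $t_i$ of the rational function $\Tr_{L/K}(a\beta_l^*)$ is at most $[\kappa_i:k_i]$ times that degree. This holds for every $i$, so these rational functions are quotients of polynomials of bounded total degree. After clearing denominators, we may take for $W$ the space of all sums $\sum p_l\beta_l$, where the $p_l\in k[t_1,\dots,t_s]$ have degree at most a fixed number.

\medskip

\textbf{Step 3.} We show that $Z$ is finite. The condition $F(w_0,\dots,w_N)=0$ defines a reduced closed subscheme $\Sigma$ of the projective space of lines in the $k$-vector space $W^{N+1}$. There is a tautological rational map $\Sigma_L\dashrightarrow X$. It is defined at all points of $\Sigma(k)$, and by Step 2 the image of $\Sigma(k)$ contains $Z$.

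Suppose that $Z$ is infinite. Then some irreducible component of $\Sigma$ has two $k$-points which map to distinct points of $Z$. Join them by an irreducible curve over $k$, and let $\Gamma$ be its normalization. We obtain a non-constant morphism $C:=\Gamma_L\to X$ whose image is not contained in $\Lambda(X)$. It defines a point $\xi\in X(L(C))$ outside $\Lambda(X)$ with $h(\xi)>0$.

Let the $\partial_j$ act on $\cO_C=\cO_\Gamma\otimes_kL$ through the second factor. They commute and preserve $\cO_C$, and the coefficients of $F$ and of the $\partial_jF$ lie in $L$. So Setting \ref{setting} holds with $\kappa=L$ and $R=0$. Theorem \ref{thm: height inequality} gives $h(\xi)=0$, a contradiction.

\medskip

It remains to prove the last assertion of Theorem \ref{thm: complete intersections}. Let $X$ be a very general complete intersection surface of general type. Then $e\ge1$, and $\Lambda(X)=\emptyset$ by Lemma \ref{lem: plane curves}(1). If $L_0\subset\bC$ is a finitely generated field containing the coefficients of $X$, then the result for $k=\overline\bQ$ and $L=\overline\bQ L_0$ shows that $X(L_0)$ is finite. Any other model of $X$ over a finitely generated field becomes isomorphic to the given one over such a field $L_0$. Hence $X$ is Mordellic.
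\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: Mordellic}]
Assume that $d\ge\max\{5,2N-2\}$ and $(N,d)\ne(4,6)$. Then $2d\ge3N+1$, and $\Lambda(X)=\emptyset$ by Lemma \ref{lem: plane curves}(1). As in the previous proof, Theorem \ref{thm: hypersurfaces} implies that $X$ is Mordellic.

Conversely, every hypersurface of degree $d\le2N-3$ contains a line, and every smooth quartic surface contains a rational curve \cite{MM83}. Such a curve has infinitely many points in a suitable finitely generated field.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: curves}]
The assumption $2d\ge3N$ says that $2e\ge n-1$, and in particular $e\ge1$. Let $f:C\to X$ be as in the statement, and let $g$ be the genus of $C$. We may assume that $F$, $C$ and $f$ are defined over an algebraically closed subfield $\kappa\subset\bC$ of finite transcendence degree. Let $E:=\kappa(C)$, and let $x\in X(E)$ be the point defined by $f$.

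Choose an effective divisor $R$ of degree $4g$ on $C$. The line bundle $T_C(R)$ has degree $2g+2$. So it has a nonzero global section $\partial_0$, and $H^1(C,T_C(R))=0$. Since $C$ is smooth, every derivation of $\kappa$ extends locally to $\cO_C$, and the differences of the local extensions form a cocycle with values in $T_C$. This cocycle is a coboundary in $T_C(R)$. Hence the derivation extends to a derivation $\cO_C\to\cO_C(R)$.

Extend a basis of $\Der_\bQ(\kappa)$ in this way. Together with $\partial_0$, these derivations span $\Der_\bQ(E)$, and they satisfy the conditions of Setting \ref{setting}. The corresponding derivatives of $F$ span $S_d$, because the coefficients of $F$ are algebraically independent. The derivation $\partial_0$ kills $F$. It does not kill all the affine coordinates of $x$, because $f$ is not constant. By Lemma \ref{lem: degree of Q}(2) we have $q\le n-1\le2e$.

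Lemma \ref{lem: plane curves}(2) and Theorem \ref{thm: height inequality}(3) now give a constant $\gamma>0$, depending only on $N$ and $d$, such that
\[
\deg f^*\cO_X(1)\le\gamma g.
\]
This rules out $g=0$. It also rules out $g=1$, since we could then compose $f$ with isogenies of arbitrarily large degree. For $g\ge2$ we have $g\le2g-2$, so we may take $\epsilon=1/\gamma$.

Finally, a very general sextic threefold has $2d=3N$, and it contains no line by Lemma \ref{lem: plane curves}(1). It is therefore algebraically hyperbolic.
\end{proof}

\end{document}
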